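# Weakly self-interacting random walks are transient in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that once-reinforced random walk on $\mathbb Z^d$ with small reinforcement is transient and satisfies an invariance principle for every $d\ge3$. This is the weak-reinforcement half of the Beffara–Sidoravicius conjecture, previously known for $d\ge6$. We also prove transience, and convergence to Brownian motion up to a time change, for a general class of local symmetric weak interactions. This class includes the "true" self-avoiding walk of Amit, Parisi and Peliti.

## 1. Results

A *memory* $\omega$ assigns a nonnegative integer to each directed nearest-neighbour edge of $\mathbb Z^d$, and has finite support. Put $\omega(y)=\sum_{y'}\omega(y,y')$. A walker at $x$ steps to a neighbour $y$ with probability $p(\omega;x,y)$, after which $\omega(x,y)$ increases by one. Write $P^{\omega,x}$ for the law of this walk $X$. The walk is *fresh* if it starts from the zero memory $\varnothing$. We assume:

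* **(A1)** $p(\omega;x,\cdot)$ depends only on the numbers $\omega(y,\cdot)$ with $|y-x|\le1$.
* **(A2)** The rule $p$ is invariant under all automorphisms of the lattice.
* **(A3)** $p(\omega;x,y)\ge\frac1{2d}\exp\big(-\varepsilon[1+\omega(x,y)+\omega(y)]\big)$.

For *once-reinforced random walk* (ORRW), $p$ is proportional to $1+g\mathbf 1\{\omega(x,y)+\omega(y,x)>0\}$, and (A3) holds with $\varepsilon=|\log(1+g)|$. For the *true self-avoiding walk* (TSAW), $p$ is proportional to $e^{-g\omega(y)}$ with $g>0$, and $\varepsilon=g$. The site version of ORRW and the bond version of TSAW are also covered.

**Previous results.** ORRW was introduced by Davis [D]. Beffara and Sidoravicius conjectured that for $d\ge3$ it is transient for small $g$ and recurrent for large $g$; see [K, EK]. Elboim and Kozma [EK] proved transience and an invariance principle for $d\ge6$ and small $g>0$. For $d=3,4,5$, neither recurrence nor transience was known for any $g>0$; see [BP]. There the available results were lower bounds on the range, of order $n^{d/(d+2)}$ [CT] and $n^{d/(d+1)}$ [BP].

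Amit, Parisi and Peliti [APP] predicted Brownian behaviour of TSAW for $d\ge3$. Horváth, Tóth and Vető [HTV] proved diffusive bounds, and a central limit theorem for special rates, for a continuous-time variant started from a stationary random local time profile. Their results do not cover the empty initial profile.

**Theorem 1.** *For every $d\ge3$ there is $\varepsilon_0>0$ such that, under (A1)–(A3) with $\varepsilon\le\varepsilon_0$, the fresh walk almost surely visits each site finitely often. Moreover, $X/R$ converges in law to Brownian motion up to a time change as $R\to\infty$.*

The time change is given explicitly in (17).

**Theorem 2.** *For every $d\ge3$ and all sufficiently small $|g|$, ORRW is transient, and $(X_{\lfloor nu\rfloor}/\sqrt n)_{u\ge0}$ converges in law to $\sigma_gB$. Here $B$ is standard Brownian motion, $\sigma_g>0$, and $\sigma_g\to d^{-1/2}$ as $g\to0$.*

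We do not treat large reinforcement, and we identify the time change only for ORRW.

**Method.** The starting point is the expansion of van der Hofstad and Holmes [HH, §3.1 and Proposition 6.1]. They compare a walk with a history to the walk that has forgotten it. The correction requires an intersection with the history. It has total mass zero, so it acts through a gradient, and it can be expanded again in the same way. Their estimates need return bounds uniform over all histories, which are unavailable here.

We apply this comparison to cubes of memory, inductively in the scale. Forgetting a cube of size $L=K\ell$ is telescoped into forgetting cubes of size $\ell$. The past visits about $K^2$ of these, the future meets each with probability about $K^{2-d}$, and the gradient gives $K^{-1}$. The resulting factor $K^{3-d}$ is a contraction for $d\ge4$. For $d=3$ we show that each small cube acts through a vector that is odd under reflection, and that these vectors cancel.

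The adversary and the product bound of Section 2 are adapted from [EK], whose induction builds on [ES]. The use of symmetry and the tolerance of rare bad regions follow ideas from random environments [BK, SZ, BZ]. Section 6 uses an odometer in the spirit of [LP].

Besides standard martingale theorems, we use two facts about simple random walk [LL]. Its Green function is asymptotic to a constant times $|x|^{2-d}$. A function harmonic and bounded by one in a ball of radius $s$ has gradient $O(1/s)$ in the concentric ball of radius $3s/4$.

## 2. Erasure and controlled walks

Fix a large odd integer $\Lambda=\Lambda(d)$. A *scale* is a power of $\Lambda$. An *$s$-cell* is a cube of side $s/\Lambda$ centred at a point of $(s/\Lambda)\mathbb Z^d$. The partitions into cells are nested. Let $B(z,s)$ be the open Euclidean ball, and put $N_s=\lceil\log^3s\rceil$.

*Erasing* a set $S$ means setting $\omega(x,\cdot)=0$ for $x\in S$. The result is denoted $\omega\setminus S$. We call $\omega$ *blank* on $S$ if $\omega\setminus S=\omega$.

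A *sojourn* at $(z,s)$ begins when the walker is in $B(z,s)$ and no sojourn is in progress. It ends when the walker leaves $B(z,2s)$. Let $n_s(z)$ be the number of sojourns begun so far.

For a finite set $H$, let $X^H$ be the ordered list of steps that start outside $H$ or next to its complement. The times of the steps are not recorded. By (A1), the initial memory and this list determine the transition probabilities outside $H$.

An *observable* is a function $f$ of the path with $|f|\le1$. It is *hidden on $H$* if it is a function of $X^H$ up to a stopping time of that list. This time, possibly infinite, is the *end* of $f$. Such an $f$ is also hidden on subsets of $H$.

For an $s$-cell $Q$ with centre $z$, consider $X^{B(z,s)}$ up to the end of the $N_s$-th sojourn. Let $D_Q(\omega,x)$ be the total variation distance between its laws under $P^{\omega,x}$ and $P^{\omega\setminus Q,x}$. If $f$ is hidden on $B(z,s)$, then
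$$
|E^{\omega,x}f-E^{\omega\setminus Q,x}f|\le3D_Q+2P^{\omega,x}(N_s\text{ sojourns occur before }f\text{ ends}).\tag{1}
$$

### Processes

A *history* is an initial state followed by finitely many moves and erasures. It is *$s$-open* if it has no erasure, or if the path since the last erasure is a single point or has diameter at least $s$.

An *$(s,U)$-process* starts anywhere, with any memory that is blank on $U$. It is run by a controller who sees the history and may randomise.

* From a site of $U$, the walker moves according to $p$.
* From other sites, the controller chooses the nearest-neighbour move. The memory is updated as usual.
* At an $s$-open history, the controller may erase any finite union of $s$-cells.

An $(s,U)$-process is an $(s',U')$-process whenever $s'\le s$ and $U'\subset U$. A *continuation* of a history is any controlled evolution from it. The *free* continuation follows $p$ everywhere and erases nothing.

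The walker almost surely leaves every finite subset of $U$. Indeed, if $x\in U$ is visited infinitely often and a neighbour $y$ only finitely often, then (A3) bounds $p(\omega;x,y)$ below, a contradiction.

For a bounded function $\varphi\ge0$ of histories, let $\bar\varphi(\mathfrak h)$ be the supremum of its expectation over continuations of $\mathfrak h$ and stopping times.

**Lemma 1.**

(a) *$\bar\varphi$ is a supermartingale along every process. It does not increase at an erasure or at a move from outside $U$.*

(b) *Suppose every process meets a set $\mathfrak B$ of histories with probability at most $\pi$. Then the histories from which some continuation meets $\mathfrak B$ with probability above $\delta$ are met with probability at most $\pi/\delta$.*

(c) *Let $U_1,\dots,U_m$ be disjoint. If every $(s,U_i)$-process meets $\mathfrak B_i$ with probability at most $\pi$, then an $(s,\bigcup U_i)$-process meets all the $\mathfrak B_i$ with probability at most $\pi^m$.*

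*Proof.* Part (a) follows by taking one action and then continuing almost optimally. Part (b) is the maximal inequality. For (c), let $\varphi_i$ indicate that $\mathfrak B_i$ has been met. At each action at most one of the $\bar\varphi_i$ can increase, so their product is a supermartingale. ∎

## 3. The induction

Put
$$
\iota=10^{-5},\quad\alpha=d-2-\iota,\quad\gamma=10^{-4},\quad q=10^4d,\quad\theta=\frac{\gamma}{100d}.
$$
Let $s^-$ be the largest scale not exceeding $s^{1-\theta}$.

A history is *$(t,\delta)$-regular* if, in every continuation, the displacement $\xi$ on leaving the ball of radius $t$ around the walker satisfies
$$
|E\xi|\le\delta t,\qquad\|E\xi\xi^T-t^2I/d\|\le\delta t^2 .
$$

Choose $o$ uniformly in $B(0,s/2)$ and run a fresh walk from $0$ until it leaves $B(o,s)$. Let $\mu_s$ be the law of its endpoint. The induction hypotheses at scale $s$ are as follows.

**(H1)** For every $s$-cell $Q$ with centre $z$, every $(s,B(z,100s))$-process and every stopping time,
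$$
E\big[D_Q^q;\ \text{the history is $s$-open},\ n_s(z)\le N_s\big]\le s^{-\gamma q}.
$$

**(H2)** For every $(s^-,B(z,100s))$-process, with probability at least $1-e^{-\log^2s}$, all its histories with $n_s(z)\le3N_s$ and $X\in B(z,30s)$ are $(s/\Lambda^2,\Lambda^{-5})$-regular.

**(H3)** $\|\mu_s-\mu_s(\cdot+y)\|_{TV}\le\frac12$ whenever $|y|\le se^{-\sqrt{\log s}}$.

**Proposition 2.** *There is $L_0=L_0(d)$, independent of the rule, with the following property. If $L\ge L_0$ is a scale and (H1)–(H3) hold at all scales in $[\sqrt L,L)$, then they hold at $L$.*

**The base case.** Fix a large scale $s$. We check the hypotheses at $s$ for small $\varepsilon$.

From any point of $B(z,50s)$ there is a path in that ball, of length at most $Cs$, that increases $n_s(z)$. Suppose at most $A$ moves have been made from this ball, and that $\varepsilon(1+A)\le\frac12$. By (A3), each step of such a path has probability at least $1/(4d)$.

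Make repeated attempts to follow these paths. For any $\delta>0$, this gives an $A$ such that, for small $\varepsilon$, with probability $1-\delta$ at most $A$ moves are made from $B(z,50s)$ while $n_s(z)\le4N_s$.

During these moves, and any fixed number of further moves, the transition probabilities in $B(z,49s)$ are within $O_{A,s}(\varepsilon)$ of uniform, whatever is erased. Coupling the two walks defining $D_Q$ step by step gives (H1). Coupling with simple random walk gives (H2). It also gives (H3), since for simple random walk the distance in (H3) is $O(|y|/s)$ by the gradient estimate.

Thus Proposition 2 implies that, for $\varepsilon\le\varepsilon_0(d)$, the hypotheses hold at every scale $s\ge\sqrt{L_0}$. Sections 4–7 prove the proposition.

### Conventions for the inductive step

Fix a large scale $L$, and put
$$
r=L^-,\qquad b=L^{1-\theta/2}.
$$
Constants depend only on $d$. We write $A\lesssim B$ or $A=\tilde O(B)$ for $|A|\le(\log L)^CB$. A quantity is *negligible* if it is at most $e^{-c\log^2L}$. Negligible additive errors are usually omitted.

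A *frame* is a pair $(z,s)$, where $s\in[L^{1-\theta/4},L]$ is a scale at which (H2) is known. Thus $s=L$ is allowed only after Section 6.3. The processes of the frame are the $(r,B(z,100s))$-processes. Its *window* is the period during which $n_s(z)\le3N_s$. Statements about continuations concern their part inside the window.

A property holds *typically* if, for every process of the frame, the probability that it ever fails in the window is negligible. We may intersect $L^C$ typical properties. By Lemma 1(b), a typical property also typically persists in every continuation, up to negligible conditional probability.

A *typical history* has the typical properties established so far, in this stronger form. We use this strengthening a bounded number of times. Initial histories are typical.

## 4. Basic estimates

### 4.1 Hitting estimates

Call a history *good at distance $a$* if it is $(t,\delta)$-regular for some $1\le t\le a/\Lambda$ and $\delta\le t/(\Lambda a)$. If $|X-y|=a$ and $k\in\{\alpha,d\}$, Taylor's formula then gives
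$$
E|X+\xi-y|^{-k}-a^{-k}=t^2a^{-k-2}\Big(\frac{k(k+2-d)}{2d}+O(\Lambda^{-1})\Big).
$$
For large $\Lambda$ this is negative when $k=\alpha$ and positive when $k=d$. Optional stopping gives the following bounds, valid as long as the history stays good at distance $|X-y|$.

* **(B1)** From distance $a'\ge2a$, the probability of hitting $B(y,a)$ is at most $(1.1a/a')^\alpha\le0.6$.
* **(B2)** From $B(y,ka)$, the probability of hitting $B(y,a)$ before leaving $B(y,2ka)$ is at least $c(k)>0$. This constant does not depend on $\Lambda$.

**Lemma 3.** *In a frame $(z,s)$, the following hold typically.*

(a) *$n_{s'}(y)<N_{s'}$ for all $y\in B(z,10s)$ and all scales $s'\in[\sqrt L,s)$.*

(b) *If $X\in B(z,10s)$, the history is good at all distances in $[\sqrt L,100s]$.*

*Proof.* By (H2), we may assume that the history is good at distances in $[s/\Lambda,100s]$ whenever $X\in B(z,30s)$.

Start a trial whenever the walker is in $B(z,12s)$ and no trial is running. End it when $n_s(z)$ increases or the walker leaves $B(z,26s)$. By (B2), applied after the walker has left $B(z,2s)$, the first outcome has conditional probability at least $c$. Hence the window contains at most $CN_s$ trials, except with probability $e^{-cN_s}$.

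By (B1), the number of sojourns at $(y,s)$ in each trial is dominated by a geometric variable. So $n_s(y)\le C'N_s$, with the same type of error, and $C'$ does not depend on $\Lambda$.

Each of these sojourns except the first reaches $B(y,s/\Lambda)$ with probability at most $(1.2/\Lambda)^\alpha$. It then contains a geometrically dominated number of sojourns at $(y,s/\Lambda)$. For large $\Lambda$, the resulting dominating sum has mean at most $N_s/4$. It is therefore less than $N_{s/\Lambda}$, except with probability $e^{-cN_s}$.

Repeat with $(y,s/\Lambda)$ in place of $(z,s)$, and so on down the scales. This proves (a). Part (b) follows from (a) and (H2). ∎

We record two consequences for continuations of a typical history. First, for $y\in B(z,9s)$ and $a\ge r$,
$$
P(\text{hit }B(y,a))\lesssim\Big(\frac a{|X-y|\wedge s}\Big)^\alpha.\tag{2}
$$
To see this, take the largest scale $s'\le(|X-y|\wedge s)/\Lambda$, and apply (B1) to each of the fewer than $N_{s'}$ sojourns at $(y,s')$. If $s'\le4a$, the bound is trivial.

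Second, suppose the walker is within $10r$ of the complement of a ball $B\subset B(z,9s)$. Then
$$
P(\text{it moves distance }b\text{ before leaving }B)\le L^{-c}.\tag{3}
$$
Indeed, from distance at most $a$ from $B^c$, (B2) for an exterior ball gives probability at least $c$ of leaving $B$ before moving $10a$. There are $c\log(b/r)$ successive attempts.

### 4.2 Smoothing

Let $s\in[r,L)$ be a scale. The law $\mu_s$ has the lattice symmetries and is supported in $s/2\le|y|\le2s$. Hence $|\hat\mu_s(k)|\le1-cs^2|k|^2$ for $|k|\le1/(2s)$.

For other $k\in[-\pi,\pi]^d$, choose $y$ on a coordinate axis, in the range allowed by (H3), with $ce^{-\sqrt{\log s}}\le|k\cdot y|\le\pi$. The measure $\nu=\min(\mu_s,\mu_s(\cdot+y))$ has mass at least $\frac12$, and $\mu_s\ge\frac12(\nu+\nu(\cdot-y))$. Therefore $|\hat\mu_s(k)|\le1-ce^{-2\sqrt{\log s}}$.

Write $\nabla$ for the lattice gradient. Fourier inversion gives
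$$
\sup|\nabla^j\mu_s^{*n}|\le C(s\sqrt n)^{-d-j}\qquad(j\le2,\ n\ge e^{3\sqrt{\log L}}).
$$
Put $G_s=\sum_{n\ge0}\mu_s^{*n}$. Combining the last bound with Hoeffding's inequality yields
$$
\|\nabla^j\mu_s^{*n}\|_1\lesssim(s\sqrt n)^{-j},\qquad|\nabla^jG_s(y)|\lesssim s^{-2}|y|^{2-d-j},\tag{4}
$$
for $e^{3\sqrt{\log L}}\le n\le L^2$ and $se^{2\sqrt{\log L}}\le|y|\le L$.

**Lemma 4 (one step).** *Let $s\in[r,L)$ be a scale, let $\omega$ be blank on $B(y,110s)$, and let $f$ be hidden on $B(y,5s)$. Put $h(x)=E^{\omega,x}f$. Consider the processes that run the walk defining $\mu_s$ from $y$, erase some of the $s$-cells it visited, and then continue freely. Suppose that in each of them, up to negligible probability, $n_s(y')<N_s$ for all $y'\in B(y,3s)$ until $f$ ends. Then*
$$
|h(y)-\mu_s*h(y)|\le Cs^{-\gamma}.
$$

*Proof.* Erase the $O(1)$ visited cells one at a time, using (1) and (H1). This restores the memory $\omega$, and leaves the walker at $y$ plus a $\mu_s$-distributed displacement. ∎

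**Lemma 5 (smoothing).** *Let $(z,s)$ be a frame and let $\omega$ be blank on $B(z,100s)$. Let $f$ be hidden on $B(z,s)$ and end by the end of the $N_s$-th sojourn at $(z,s)$. Then there is a function $\tilde h$ with*
$$
E^{\omega,y}f=\tilde h(y)+O(L^{-\gamma/2})\ \text{ on }B(z,s/4),\qquad|\nabla^j\tilde h|\lesssim s^{-j}\quad(j=1,2).
$$

*Proof.* Put $h(y)=E^{\omega,y}f$. By Lemma 3, Lemma 4 applies at scale $r$ throughout $B(z,s/2)$. Take $n=\lfloor(s/(r\log^2L))^2\rfloor$ and $\tilde h=\mu_r^{*n}*h$. A $\mu_r$-walk from $B(z,s/4)$ leaves $B(z,s/2)$ within $n$ steps with negligible probability. So the error is at most $Cnr^{-\gamma}\le L^{-\gamma/2}$. The derivative bounds follow from (4). ∎

To apply Lemma 5 inside a larger frame, we *truncate* $f$: we replace it by zero if the required number of sojourns in the smaller frame is completed before $f$ ends. If $f$ ends within the larger window, Lemma 3 shows that truncation has a negligible effect from typical histories.

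## 5. Forgetting a region

For an $s$-cell $Q$ with centre $z_Q$, where $r\le s<L$, put
$$
W_Q=\bar\varphi^{1/q},\qquad\varphi=D_Q^q\,\mathbf 1\{s\text{-open},\ n_s(z_Q)\le N_s\}.
$$
The supremum is over $(s,B(z_Q,100s))$-continuations. By (H1) and Lemma 1,
$$
P(W_Q\text{ ever exceeds }\kappa)\le(s^{-\gamma}/\kappa)^q.\tag{5}
$$

Fix a frame $(z,s)$. Call an $r$-cell with centre in $B(z,8s)$ *bad* at a history if $W_Q>r^{-\gamma/2}$. A given cell is ever bad with probability at most $r^{-d/2}$, and there are at most $CL^{\theta d}$ cells. By Lemma 1(c), typically there are no $\lceil\log L\rceil$ bad cells whose centres are mutually $200r$ apart. So the bad cells are typically covered by $\lceil\log L\rceil$ balls of radius $201r$.

Now fix a typical history with the walker at $x\in B(z,5s)$. Below, "bad" refers to this history. We have two facts.

**(F1)** There is $R_0\in[b,b\log^2L]$ such that the sphere of radius $R_0$ about $x$ is at distance at least $b$ from the bad cells. By (2), after leaving $B(x,R_0)$ the walker comes within $10r$ of a bad cell with probability at most $L^{-\theta/3}$.

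**(F2)** Suppose a continuation erases, at a stopping time, an $r$-cell $Q$ that is not bad. Let $f$ be hidden on $B(z_Q,r)$ and end within the window. The erasure changes the expectation of $f$ under the free continuation by at most $Cr^{-\gamma/2}$ in mean absolute value. This follows from (1), Lemma 3(a) and the definition of $W_Q$.

The errors in (3) and in the next two proofs are $O(L^{-c})$. Fix $\beta\in(0,\theta/10)$ so small that they are all at most
$$
\eta=L^{-\beta}.
$$

**Lemma 6 (forgetting).** *Let $(\omega,x)$ be the state at a typical history, with $x\in B(z,5s)$. Let $S\subset B(z,7s)$ be a union of $r$-cells containing $B(x,2b\log^2L)$. Let $f$ be hidden on the $r$-neighbourhood of $S$ and end within the window. Then*
$$
E^{\omega,x}f=E\big[E^{\omega\setminus S,Y}f\big]+O(\eta),
$$
*where $|Y-x|\lesssim b$ and the random state $(\omega\setminus S,Y)$ is reached by a continuation.*

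*Proof.* Run freely until the walker leaves $B(x,R_0)$, at $Y$. The observable does not see this part of the path. Erase the bad cells of $S$. This affects the walk only if it comes next to them, so by (F1) it costs $O(L^{-\theta/3})$. Erase the other cells of $S$ one at a time. By (F2), this costs $C(L/r)^dr^{-\gamma/2}\le L^{-\gamma/3}$. ∎

**Lemma 7 (regularity).** *A typical history with $n_s(z)\le2N_s$ and $X\in B(z,5s)$ is $(t,\eta)$-regular for every $t\in[L^{1-\theta/5},s/3]$.*

*Proof.* Let $x$ be the present position, $\sigma$ the exit time of $B(x,t)$, and $\xi=X_\sigma-x$. Let $f(X_\sigma)$ be one of $\xi_i/(2t)$ and $\xi_i\xi_j/(4t^2)$, and put $u(\omega,y)=E^{\omega,y}f(X_\sigma)$. Let $Z$ be the union of the bad cells and all $r$-cells not contained in $B(x,t-2r)$.

Fix a continuation, with states $(\omega_n,X_n)$. Let $\tau_0$ be the first $r$-open time after the walker leaves $B(x,R_0)$. Let $\tau_1\ge\tau_0$ be the first $r$-open time at which it is within $4r$ of $Z$. The walker is always within $r+1$ of its position at the preceding open time. So it stays at distance greater than one from $Z$ during $[\tau_0,\tau_1]$. On this interval, therefore, $u(\omega_n\setminus Z,X_n)$ is a martingale apart from its jumps at erasures.

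Between two erasure times the path has diameter at least $r$. It therefore begins a sojourn at $(y,r/\Lambda)$ for some $y$ in a grid of mesh $r/\Lambda^2$. By Lemma 3 there are $\tilde O((L/r)^d)$ erasure times before $\sigma$.

At any one of these times, the controller could instead erase $Z$ and then erase the intended cells one at a time. So (F2) bounds the total expected size of the jumps by
$$
\tilde O\big((L/r)^{2d}r^{-\gamma/2}\big)\le L^{-\gamma/3}.
$$
In the same way, $u(\omega_{\tau_0}\setminus Z,X_{\tau_0})$ may be replaced by $u(\varnothing,X_{\tau_0})$. By Lemma 5 at the smallest scale above $L^{1-\theta/4}$, the latter equals $u(\varnothing,x)+\tilde O(L^{-\theta/4})$.

By (F1), except with probability $L^{-\theta/3}$, the point $X_{\tau_1}$ is within $10r$ of $B(x,t)^c$. Apply (3) both to the given continuation and to the free continuation after erasing $Z$ at $\tau_1$. In both, the conditional mean of $f(X_\sigma)$ is $f(X_{\tau_1})+O(b/t+L^{-c})$. Hence
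$$
Ef(X_\sigma)=u(\varnothing,x)+O(L^{-c}).
$$
For the fresh walk, (A2) gives $E\xi=0$ and $E\xi\xi^T=E|\xi|^2I/d$, while $t\le|\xi|\le t+1$. ∎

### Occupation estimates

A *$t$-chain* is a sequence of positions $Y_0,Y_1,\dots$ in which $Y_{i+1}$ is the next exit point from $B(Y_i,t)$. Suppose that
$$
L^{1-\theta/5}\le t\le w\le a\le tL^{\beta/2},\qquad t\le s/3,
$$
and stop the chain at the first history that is not $(t,\eta)$-regular.

Optional stopping for $|Y-y|^2$ bounds the expected number of steps before leaving a ball of radius $a$ by $C(a/t)^2$.

Next consider a slab $|x_1-y_1|\le3w$. The convex function $w\sqrt{w^2+(x_1-y_1)^2}$ gains at least $ct^2$ in mean at steps from the slab, and loses at most $\eta tw$ at any step. So the expected number of steps from the slab before leaving the ball is at most $Caw/t^2$.

Both bounds hold from every starting history. By Markov's inequality and restarting, both counts have exponential tails on these scales.

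Cover the ball by $O(1)$ balls whose radius is a scale comparable to $a/\Lambda$, and use Lemma 3(a) to bound the number of sojourns in each. We conclude that typically, while $n_s(z)\le2N_s$, for each ball of radius $a$ in $B(z,3s)$ and each coordinate slab of width $w$,
$$
\#\{\text{grid cubes of side }t\text{ visited in the ball and the slab}\}\lesssim aw/t^2.\tag{6}
$$
In particular, the path visits $\tilde O((a/t)^2)$ such cubes in the ball.

## 6. Proof of (H2) and (H3) at scale $L$

Fix an $(r,B(z,100L))$-process and write $N=N_L$. Let $\rho$ be the largest scale not exceeding $L(\log L)^{-1/(10d)}$, and put $t=\rho/\log L$. Let $(Y_i)$ be the $t$-chain started at time zero.

### 6.1 The odometer

Fix a smooth $\chi:\mathbb R^d\to[0,1]$ that equals one on $B(0,3)$ and is supported in $B(0,4)$. Summing over the chain points so far, put
$$
u(y)=(t/\rho)^2\sum_i\chi\big((Y_i-y)/\rho\big).
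$$
For every process of the frame $(y,\rho)$, the following hold at all times, up to negligible probability.

* **(O1)** If $n_\rho(y)\le N_\rho$, then $|\Delta u(y)|\le\rho^{-2}(\log L)^{11/4}$, where $\Delta$ is the lattice Laplacian. If also $X\in B(y,5\rho)$, the history is $(t,\eta)$-regular.
* **(O2)** If $n_\rho(y)>N_\rho$, then $u\ge c_1N$ on $B(y,\rho)$.

The regularity in (O1) is Lemma 7. By Lemma 3 and the exponential tails above, at most $CN(\rho/t)^2$ chain points lie in $B(y,4.5\rho)$ while $n_\rho(y)\le N_\rho$.

The increments of $\chi((Y_i-y)/\rho)$ telescope to $O(1)$. They vanish except at those chain points, have size $O(t/\rho)$, and have conditional means
$$
\frac{t^2}{2d\rho^2}(\Delta\chi)\big((Y_i-y)/\rho\big)+O\big((t/\rho)^3\big).
$$
The error terms sum to $O(\log^2L)$. By Azuma's maximal inequality, the martingale part exceeds $c(\log L)^{11/4}$ with probability at most $\exp(-c'(\log L)^{5/2})$. Passing from the continuous to the lattice Laplacian costs $O(N\rho^{-3})$. This proves (O1).

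By Doob's inequality, each of the first $N_\rho$ sojourns at $(y,\rho)$ contains at least $c(\rho/t)^2$ chain points with conditional probability at least $\frac12$. Since $u$ increases with time, (O2) follows.

Call $y\in B(z,99L)$ *faulty* if (O1) or (O2) ever fails at $y$. By Lemma 1(c), there is a constant $m$ such that, with probability at least $1-e^{-3\log^2L}$, the faulty points are covered by $m$ balls $B(y_k',200\rho)$.

### 6.2 Holes

Let $J$ be a large constant. Put $b_0=\sqrt{L\rho}$ and $b_1=(4J)^2b_0$, so that $\rho\ll b_0$ and $b_1\ll L$.

Declare a chain point in $B(z,32L)$ a *hole* if its history is not $(t,\eta)$-regular and it is at distance at least $b_0$ from all earlier holes. Let $T$ be the time at which the $J$-th hole appears.

An *escape phase* begins at a chain point within $b_0$ of a hole. It ends at the first chain point at distance at least $b_1$ from all existing holes. Call the steps outside these phases *ordinary*. An ordinary step from $B(z,32L)$ starts at a $(t,\eta)$-regular history.

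Start at any history before $T$, with the walker in a ball $B\subset B(z,31L)$ of radius at most $2L$. Follow the chain until the walker has left $B$, or $T$ occurs, or $(L/t)^3$ ordinary steps have been made.

The displacement during one escape phase is at most $3Jb_1$. After a phase ends, the probability that the next one begins by a return to an existing hole is at most $J(1.1b_0/b_1)^\alpha\le\frac12$, by (B1). So the number of phases is dominated by a sum of $J+1$ geometric variables. Their total displacement has $L^2$ norm $O_J(b_0)=o(L)$.

If $\nu$ is the number of ordinary steps, the whole displacement is therefore
$$
Z+Z',\qquad EZ=0,\qquad EZZ^T=E\nu\cdot t^2\big(I/d+O(\eta)\big),\qquad\|Z'\|_2=o(L).\tag{7}
$$
Here $Z$ is the martingale part of the ordinary steps, and their drift is included in $Z'$. The displacement is at most $5L$, so $E\nu\le C(L/t)^2$. For large $L$, this constant **does not depend on $J$**. In particular, the cap $(L/t)^3$ is reached with probability $o(1)$.

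Restarting gives exponential tails. Summing over sojourns at $(z,L)$, we obtain the following with probability at least $1-e^{-N}$. Up to time $T$, and while $n_L(z)\le3N+1$,
$$
\#\{\text{ordinary steps from }B(z,L)\}\le C_2N(L/t)^2,\tag{8}
$$
where $C_2$ does not depend on $J$.

### 6.3 There are few holes

We claim that, for large $J$,
$$
P\big(T\text{ occurs while }n_L(z)\le3N+1\big)\le e^{-2\log^2L}.\tag{9}
$$
Suppose that this event occurs, and that both (8) and the covering of the faulty points hold. At most $m$ holes are faulty. By (O1) and (O2), each other hole $y_j$ satisfies $u\ge c_1N$ on $B(y_j,\rho)$ at time $T$.

Let $G_0$ be the simple random walk Green function, normalised so that $G_0(x)\sim|x|^{2-d}$. Put
$$
\psi(x)=\rho^{d-2}\Big[\sum_j\big(G_0(x-y_j)-(60L)^{2-d}\big)-C_3\sum_kG_0(x-y_k')\Big].
$$
The holes are $b_0$-separated, so $\rho^{d-2}\sum_jG_0(x-y_j)\le2$ whenever $|x-y_j|\ge\rho-1$ for all $j$. Choose $C_3=C_3(d)$ so that $\psi\le0$ at such points of the balls $B(y_k',200\rho)$. Also, $\psi\le0$ outside $B(z,98L)$.

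Let $\Omega$ consist of the points $x\in B(z,98L)$ with $n_\rho(x)\le N_\rho$ that lie outside all the balls $B(y_j,\rho)$ and $B(y_k',200\rho)$. On $\Omega$, the function $\psi$ is harmonic and (O1) applies. On the outer boundary of $\Omega$ we have $u\ge c_1N\psi/2$, by (O2) and the preceding paragraph. The maximum principle gives
$$
u\ge\tfrac12c_1N\psi-C(L/\rho)^2(\log L)^{11/4}\quad\text{on }\Omega .
$$
By (O2), this also holds at the remaining points of $B(z,98L)$ outside those balls.

Sum over the points of $B(z,L/2)$ that are outside the balls $B(y'_k,200\rho)$ and at distance at least $2b_1$ from all holes. These points are within $33L$ of each $y_j$, and $(L/\rho)^d(\log L)^{11/4}=o(N)$. So the sum of $u$ is at least
$$
(cJ-Cm)N\rho^{d-2}L^2 .
$$
Each chain point contributes at most $Ct^2\rho^{d-2}$ to this sum. Every contributing point lies in $B(z,L)$ and starts an ordinary step. This contradicts (8) for large $J$, and proves (9).

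Now apply Lemma 1(b) with $\delta=1/L$. Outside an event of probability $e^{-\log^2L}$, from every history of the process, each continuation realises the event in (9) with probability at most $1/L$.

Take such a history with $n_L(z)\le3N$ and $X\in B(z,30L)$. Apply (7) to the ball of radius $a=L/\Lambda^2$ around the walker. Before the exit, $n_L(z)$ increases by at most one. Hence $E\xi=o(L)$, and $E\xi\xi^T$ is a scalar matrix up to $o(L^2)$. Its trace is $a^2+O(a)$. This proves (H2) at $L$.

### 6.4 Proof of (H3)

Moving the starting point by $y$ changes the law of the centre $o$ by $O(|y|/L)$ in total variation. For fixed $o$, apply Lemma 5 in the frame $(0,L/\Lambda)$ to the truncated indicator of any set of exit points. The truncation is justified in the frame $(0,L)$, which is now available. The exit laws from $0$ and from $y$ thus differ by $\tilde O(|y|/L)+O(L^{-\gamma/2})$. This is $o(1)$ in the range required by (H3).

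## 7. Proof of (H1) at scale $L$

Let $M$ be the largest scale with $M^{1800}\le L^{\beta/10}$, and put
$$
K=M^{1800},\qquad\ell=L/K .
$$
Thus $\eta\le K^{-10}$.

Fix an $L$-cell $Q_0$ with centre $z_0$, an $(L,B(z_0,100L))$-process, and a stopping time. Let $\mathfrak h_0$ be the stopped history. We work in the frame $(z_0,L)$, on the event that $\mathfrak h_0$ is $L$-open and $n_L(z_0)\le N_L$.

**Claim.** *Fix $\kappa\in[\ell^{-\gamma},M]$. Outside an event of negligible probability, if $W_Q(\mathfrak h_0)\le\kappa$ for all $\ell$-cells in $B(z_0,L)$, then $D_{Q_0}\le\kappa M^{-1/2}$.*

Given the claim, (5) bounds the probability that $D_{Q_0}>\kappa M^{-1/2}$ by $CK^d(\ell^{-\gamma}/\kappa)^q$. Sum over dyadic $\kappa$ and use $\gamma q=d$. The expectation in (H1) is then
$$
\lesssim K^d\ell^{-\gamma q}M^{-q/2}=L^{-\gamma q}M^{-1400d},
$$
which proves (H1).

To prove the claim, let $f$ be any observable of the list defining $D_{Q_0}$. It ends within the window. For a later history $\mathfrak h$, let $u(\mathfrak h)$ be the conditional expectation of $f$ under the free continuation. For an $\ell$-cell $Q$, put
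$$
\Phi_Q(\mathfrak h)=u(\mathfrak h)-u(\mathfrak h\text{ followed by the erasure of }Q).
$$
All estimates below are uniform in $f$.

### 7.1 Erasing one cell

Let $y_0\in B(z_0,L/2)$. Apply Lemma 6 to the union of the $r$-cells meeting $B(y_0,L/4)$. Then truncate, and apply Lemma 5 in the frame $(y_0,L/\Lambda)$. For typical histories with $X\in B(y_0,L/(5\Lambda))$, this gives
$$
u(\mathfrak h)=\tilde h(X)+O(\eta),\qquad|\nabla^j\tilde h|\lesssim L^{-j}\quad(j=1,2).\tag{10}
$$
The function $\tilde h$ depends only on $y_0$, the memory outside $B(y_0,L/4)$, and the list $X^{B(z_0,L)}$ so far.

Let $Q$ have centre $z\in B(z_0,L/3)$, and let $\mathfrak h$ be typical and $\ell$-open. We couple the lists $X^{B(z,\ell)}$ of the free walks with and without the erasure of $Q$.

As long as the lists agree, the two walks have the same transition probabilities between sojourns at $(z,\ell)$, and we couple them identically there. On each sojourn we maximally couple the conditional laws of the lists, given the lists so far.

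For $k\le N_\ell$, the first disagreement occurs in sojourn $k$ with probability at most $2D_Q$. Indeed, the mean distance between two conditional laws is at most the distance between the joint laws plus the distance between the marginals.

Let $Z,Z'$ be the endpoints of the first sojourn in which the lists disagree. Both are within $2\ell+1$ of $z$, and (10) holds for both walks with the same $\tilde h$. So the conditional expectations of $f$ differ by
$$
\tilde h(Z)-\tilde h(Z')+O(\eta).\tag{11}
$$
If there is no disagreement, the values of $f$ agree. Sojourns after the $N_\ell$-th are negligible by Lemma 3. Hence $|\Phi_Q|\lesssim K^{-1}D_Q$.

If the walker starts outside $B(z,300\ell)$, postpone the erasure until it enters $B(z,200\ell)$. This does not change the law of the path. The history is then $\ell$-open, and $W_Q$ has not increased. By (2), in all cases,
$$
|\Phi_Q(\mathfrak h)|\lesssim K^{-1}\Big(\frac\ell{(|X-z|\vee\ell)\wedge L}\Big)^\alpha W_Q(\mathfrak h).\tag{12}
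$$

Erase the $\ell$-cells of $Q_0$ one at a time. Only visited cells contribute. By (6) and (12),
$$
D_{Q_0}\lesssim\kappa K^{-1}\sum_{\ell\le a\le2L,\ a\text{ dyadic}}(a/\ell)^{2-\alpha}.
$$
For $d\ge4$ this is $\tilde O(\kappa K^{\iota-1})$, which proves the claim. **For the rest of this section $d=3$**, so $\alpha=1-\iota$.

### 7.2 The first-order term

In the coupling above, let $v_Q$ be the expectation of $Z-Z'$ on the event that a disagreement occurs within $N_\ell$ sojourns and before the exit from $B(z,M\ell/2)$.

This vector is defined for every state. It depends only on the position and on the memory in $B(z,M\ell)$. It changes sign when the state is reflected through $z$, and $|v_Q|\le10N_\ell\ell D_Q$.

Suppose that $\mathfrak h$ is typical and $\ell$-open, that $X\in B(z,200\ell)$, and that $W_{Q'}\le\kappa$ for all cells $Q'$ meeting $B(z,\ell)$. Then
$$
\Phi_Q(\mathfrak h)=v_Q\cdot\nabla\tilde h(z)+\tilde O(\kappa K^{-1}M^{-\alpha}).\tag{13}
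$$
Here $\tilde h$ may be taken from (10) for any $y_0$ within $L/(6\Lambda)$ of $z$.

Indeed, Taylor expansion of (11) gives the main term, with error $\tilde O(\kappa K^{-2})$. If the lists still agree on leaving $B(z,M\ell/2)$, the two memories differ only in $B(z,\ell)$. Erasing the $O(1)$ cells $Q'$ meeting this ball, in both walks, makes the states identical. Each erasure costs $\tilde O(K^{-1}M^{-\alpha}W_{Q'})$ by (12), and $EW_{Q'}\le\kappa$ by Lemma 1(a). This proves (13).

### 7.3 A local observable seen from far away

Put $\Gamma=M^{180}$ and $\mathcal G=\ell^3G_\ell$. By (4), $\mathcal G(y)\lesssim\ell/|y|$ and $|\nabla\mathcal G(y)|\lesssim\ell/|y|^2$ in the ranges used below.

Let $A\in\{M,M^{12}\}$ and $\rho\in[\Gamma\ell,L/\Gamma^2]$. Let $z$ be the centre of an $\ell$-cell in $Q_0$. Let $F$ be an observable of the list of steps that start in $B(z,A\ell)$ before the exit from $B(z,\Gamma\rho)$. Assume that $F$ vanishes on the empty list.

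Given a memory $\omega$, let $\omega^\circ$ be its restriction to the $\ell$-cells meeting $B(z,2A\ell)$. Define $F^\circ$ like $F$, but also stop the list at the first exit from $B(z,A^3\ell)$ after the first visit to $B(z,3A\ell)$. Put
$$
\phi(y)=E^{\omega^\circ,y}F^\circ,\qquad\Theta=(\phi-\mu_\ell*\phi)\mathbf 1_{B(z,2A^3\ell)},\qquad V=\ell^{-3}\sum_y\Theta(y).
$$
We call $V$ the *charge*. Clearly $|V|\le CA^9$.

**Lemma 8.** *At a typical history with state $(\omega,x)$ and $\rho/2\le|x-z|\le2\rho$,*
$$
E^{\omega,x}F=V\mathcal G(x-z)+\tilde O\big((\ell/\rho)^\alpha A^{-\alpha}\big).
$$

*Proof.* Apply Lemma 6 to the $r$-cells in $B(z,\Gamma\rho-2r)$ that lie outside the cells retained in $\omega^\circ$. This costs $O(\eta)$ and moves the walker to a point $Y$ with $|Y-x|\le\ell$.

Erase the remaining outer memory. This can affect $F$ only through a visit to $B(z,A\ell)$ after the walker has reached radius $\Gamma\rho-4r$. By (2), the cost is $\tilde O((A\ell/(\Gamma\rho))^\alpha)$.

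Replacing $F$ by $F^\circ$ matters only if the walker visits $B(z,3A\ell)$ and then returns to $B(z,A\ell)$ from distance $A^3\ell$. This costs $\tilde O((A\ell/\rho)^\alpha A^{-2\alpha})$. So $E^{\omega,x}F=E\phi(Y)$ up to the stated error.

Lemma 4 applies to $\phi$, at scale $\ell$, whenever $2A^3\ell\le|y-z|\le\Gamma\rho/2$. To check its hypothesis, note that until the walker visits $B(z,3A\ell)$, the process coincides with one started from the empty memory, to which Lemma 3 applies. After that visit, it stays in $B(z,A^3\ell)$ until $F^\circ$ ends. The same comparison and (2) give $|\phi(y)|\lesssim(A\ell/|y-z|)^\alpha$ for $|y-z|<\Gamma\rho$.

Thus $\psi=\phi-G_\ell*\Theta$ satisfies $|\psi-\mu_\ell*\psi|\le C\ell^{-\gamma}$ in $B(z,\Gamma\rho/2)$. Outside this ball and within $2\ell$ of it, $|\psi|\lesssim A^9(\ell/(\Gamma\rho))^\alpha$. A $\mu_\ell$-walk leaves the ball in expected time $O(K^2)$. So, inside the ball,
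$$
|\psi|\lesssim A^9(\ell/(\Gamma\rho))^\alpha+K^2\ell^{-\gamma}.
$$
Finally, (4) gives
$$
G_\ell*\Theta(Y)=V\mathcal G(x-z)+\tilde O\big(A^{12}(\ell/\rho)^2\big).
$$
All these errors are admissible, since $\rho/\ell\ge\Gamma\ge A^{15}$ and $K^4\le\ell^\gamma$. ∎

Put $w=\Gamma^7\ell=L/\Gamma^3$. For the cell $Q$ with centre $z$, let $F_z$ be $v_Q/(10N_\ell\ell\kappa)$, evaluated at the first visit to $B(z,200\ell)$. Set $F_z=0$ if this vector has norm greater than one, or if the walker first leaves $B(z,\Gamma^2w)$.

Let $V_z(\omega)\in\mathbb R^3$ be the charge of $F_z$, taken componentwise, with $A=M$ and $\rho=\Gamma w$. By construction:

* $V_z$ depends only on the memory in $B(z,3M\ell)$, and $|V_z|\le CM^9$.
* $V_z=0$ if the memory is blank on $Q$.
* $V_z$ changes sign when the memory is reflected through $z$.

### 7.4 Cancellation of the charges

Partition $Q_0$ into grid cubes of side $w$, called *blocks*. A block is *interior* if it does not touch the boundary of $Q_0$. Sums over $z$ run over centres of $\ell$-cells.

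For $\lambda\ge0$, obtain $\mathfrak h_\lambda$ from $\mathfrak h_0$ by erasing each $\ell$-cell of $Q_0$ independently with probability $1-e^{-\lambda}$. Write $\omega_\lambda$ for the resulting memory.

**Lemma 9.** *For each $\lambda$, outside an event of negligible probability (uniformly in $\lambda$), every interior block $P$ satisfies*
$$
\Big|\sum_{z\in P}V_z(\omega_\lambda)\Big|\lesssim(w/\ell)^2M^{-2}.\tag{14}
$$

*Proof.* Let $\bar V_z(\omega)$ be the mean of $V_z$ after the random erasure is applied to $\omega$. It has the three properties just listed.

Given $\mathfrak h_0$, the variables $V_z(\omega_\lambda)$ split into $O(M^3)$ families of independent variables. By (6), only $\tilde O((w/\ell)^2)$ of them can be nonzero. By Hoeffding's inequality, replacing them by $\bar V_z(\omega_0)$ costs $\tilde O(M^{12}w/\ell)$, which is admissible.

An erasure by the original process either contains $Q_0$ or is disjoint from it. Call time zero, and each erasure of $Q_0$ when it is not blank, a *reset*. Between two such erasures the path visits $Q_0$ and has diameter at least $L$. By Lemma 3 there are at most $L^C$ resets. By a union bound, it suffices to control $\sum_z\bar V_z$ throughout the period between a given reset and the next, up to $\mathfrak h_0$. The sum starts at zero.

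An *excursion* at $z$ runs from an entrance to $B(z,\Gamma\ell)$ until the exit from $B(z,\Gamma^2\ell)$. The value of $\bar V_z$ changes only during such excursions. They take place well inside $Q_0$, so erasures of other $L$-cells do not affect them.

Split the centres into $O(\Gamma^6)$ residue classes modulo $3\Gamma^2\ell$. Within a class, excursions are disjoint in time. Discard an excursion in progress at the start of the period. Complete an excursion interrupted at the end by an auxiliary free walk. These modifications cost $O(M^9)$ per class.

By Lemma 3, each $z$ has $\tilde O(1)$ excursions. By (6), each class has $\tilde O((w/\ell)^2)$ excursions. Subtract from the change of $\bar V_z$ in each excursion its conditional mean at the start of that excursion. Azuma's maximal inequality, applied in each class, bounds the total of these centred changes by
$$
\tilde O(\Gamma^6M^9w/\ell)=\tilde O\big((w/\ell)^2M^9/\Gamma\big).
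$$
It remains to bound the conditional means.

*Excursions starting with a memory that is blank on $B(z,3M^{12}\ell)$.* Apply Lemma 8, with $A=M^{12}$ and $\rho=\Gamma\ell$, to the final value of $\bar V_z/(CM^9)$. Here $\omega^\circ=\varnothing$. By (A2), the functions $\phi$ and $\Theta$ are odd about $z$, so the charge is zero. The conditional mean is therefore $\tilde O(M^9\Gamma^{-\alpha}M^{-12\alpha})$.

By (6) with mesh $\Gamma\ell$, the number of excursions over all classes is $\tilde O((w/(\Gamma\ell))^2\Gamma^3)$. So these means contribute
$$
\tilde O\big((w/\ell)^2\,\Gamma^\iota M^{9-12\alpha}\big)\lesssim(w/\ell)^2M^{-2}.
$$

*Other excursions.* Their centres are within $3M^{12}\ell$ of the path, so there are $\tilde O(M^{36}(w/\ell)^2)$ of them. By (2), each has conditional mean $\tilde O(M^9(M/\Gamma)^\alpha)$. Since $\Gamma=M^{180}$, their total is also admissible. ∎

### 7.5 Completing the proof of the claim

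Erase the $\ell$-cells of $Q_0$ at independent exponential times of rate one. This gives
$$
u(\mathfrak h_0)-u(\mathfrak h_0\text{ with }Q_0\text{ erased})=\int_0^\infty E\sum_{Q\subset Q_0}\Phi_Q(\mathfrak h_\lambda)\,d\lambda,\tag{15}
$$
where $E$ averages over the random erasure. The range $\lambda>\log^2L$ is negligible. By Fubini's theorem and Markov's inequality, outside a negligible event for $\mathfrak h_0$, we may also discard the erasure patterns for which (14) fails.

Fix a remaining $\mathfrak h_\lambda$, with the walker at $x$. We show that
$$
\Big|\sum_Q\Phi_Q(\mathfrak h_\lambda)\Big|\lesssim\kappa K^\iota M^{-\alpha}.\tag{16}
$$

By (12) and (6), the blocks with centre within $2\Gamma^2w$ of $x$ contribute $\tilde O(\kappa K^\iota/\Gamma)$. The remaining non-interior blocks lie in six slabs of width $w$. They contribute
$$
\lesssim\kappa K^{-1}\sum_{w\le a\le2L,\ a\text{ dyadic}}\frac{aw}{\ell^2}\Big(\frac\ell a\Big)^\alpha\lesssim\kappa K^\iota/\Gamma^3 .
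$$

Let $P$ be any other visited block, with centre $y_0$, and put $\rho=\Gamma w$. For each $Q\subset P$, postpone its erasure until the walker enters $B(y_0,\rho)$. By (2), this entrance occurs with probability
$$
\tilde O\Big(\Big(\frac\rho{|x-y_0|\wedge L}\Big)^\alpha\Big).
$$
Let $\mathfrak h'$ be the history and $y$ the position at that time. The memory near $P$ is still $\omega_\lambda$, and the values $W_{Q'}$ near $P$ are still at most $\kappa$. Take $\tilde h$ from (10). It stays the same while the walker remains in $B(y_0,2\Gamma\rho)$.

For $Q\subset P$ with centre $z$, continue until the walker enters $B(z,200\ell)$ or leaves $B(z,\Gamma\rho)$. Use (13) in the first case and (12) in the second. In the first case $D_Q\le W_Q\le\kappa$, so the cutoff on the norm in the definition of $F_z$ has no effect. We obtain
$$
\Phi_Q(\mathfrak h')=10N_\ell\ell\kappa\,E[F_z\mid\mathfrak h']\cdot\nabla\tilde h(z)+\tilde O\big(\kappa K^{-1}(\ell/\rho)^\alpha M^{-\alpha}\big).
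$$
By Lemma 8, and the derivative bounds on $\mathcal G$ and $\tilde h$, the main term equals
$$
10N_\ell\ell\kappa\,\mathcal G(y-y_0)\,V_z(\omega_\lambda)\cdot\nabla\tilde h(y_0)
$$
up to the same error. Here replacing $z$ by $y_0$ is admissible because $M^9w/\rho=M^9/\Gamma\le M^{-1}$.

The coefficient of $V_z$ is now the same throughout $P$. Summing over the $\tilde O((w/\ell)^2)$ visited cells and using (14),
$$
\Big|\sum_{Q\subset P}\Phi_Q(\mathfrak h')\Big|\lesssim\kappa K^{-1}(w/\ell)^2(\ell/\rho)^\alpha M^{-\alpha}.
$$
Multiply by the entrance probability and sum over the blocks. By (6), $\tilde O((a/w)^2)$ visited blocks lie within distance $a$ of $x$. The total is
$$
\lesssim\kappa K^{-1}M^{-\alpha}\sum_{w\le a\le2L,\ a\text{ dyadic}}(a/\ell)^{2-\alpha}\lesssim\kappa K^\iota M^{-\alpha}.
$$
This proves (16). Since $K^\iota=M^{0.018}$, (15) gives $D_{Q_0}\le\kappa M^{-1/2}$ for large $L$. The claim and Proposition 2 follow. ∎

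## 8. Proofs of the theorems

For $\varepsilon\le\varepsilon_0$, all the preceding estimates now hold at every large scale $L$. We use the frame $(0,L)$.

### Proof of Theorem 1

By (2), the probability that the fresh walk visits $B(0,L^-)$ between its first exits from $B(0,L/\Lambda)$ and $B(0,L)$ is $\tilde O(L^{-\theta\alpha})$. This is summable over the scales. The Borel–Cantelli lemma gives transience.

Given $R$, let $L$ be the smallest scale above $R\log R$. Let $(Y_i)$ be the $t$-chain with $t=L^{1-\beta/4}$. By Lemma 7, up to negligible probability, its histories are $(t,\eta)$-regular until the walk leaves $B(0,L)$. Over $O(R^2/t^2)$ steps, the accumulated drift is $O(\eta R^2/t)=o(R)$. The martingale functional central limit theorem gives
$$
\big(R^{-1}Y_{\lfloor duR^2/t^2\rfloor}\big)_{u\ge0}\Longrightarrow(B_u)_{u\ge0}.\tag{17}
$$
Between chain points the walk moves at most $t+1=o(R)$. ∎

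### Proof of Theorem 2

It remains to identify the clock in (17). All constants below are uniform in small $|g|$.

**Step 1: an upper bound on time.** In a ball of radius $a$, the edge weights of ORRW change at most $Ca^d$ times. Between changes, the walk is reversible with conductances in $[\frac12,\frac32]$. For fixed conductances, the commute time identity bounds the expected exit time by $Ca^{d+1}$. So, from any memory, ORRW leaves the ball in expected time at most $Ca^{2d+1}$, with exponential tails on that scale.

Put $\delta=\beta/100$. We claim that typically
$$
\text{the time spent in any ball }B(y,a)\subset B(0,5L),\ r\le a\le L,\text{ is at most }a^2L^\delta.\tag{18}
$$
Since (H2) now holds at all large scales, Lemma 3 extends down to any fixed positive power of $L$. We may therefore iterate (6), with smaller scales in place of $L$, a bounded number of times. This shows that the path in $B(y,a)$ meets $\tilde O((a/a_0)^2)$ cubes of side $a_0$, for some scale
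$$
a_0\in\big[L^{\delta/(20d)},L^{\delta/(10d)}\big].
$$
Each cube is covered by $O(1)$ balls of radius $a_0$, and each such ball has $\tilde O(1)$ sojourns. A sojourn contains at most one erasure time, so up to negligible probability it lasts at most $a_0^{2d+2}$. This proves (18). The polynomial bound on exit times also lets us ignore negligible events in expectations.

**Step 2: the mean duration forgets the past.** Let $e(t)$ be the mean exit time of the fresh walk from $B(0,t)$. Take a typical history of the free walk before it leaves $B(0,L)$, with position $x$. We claim that, for $t\in[L^{1-\beta/2},L/3]$,
$$
E[\text{time to leave }B(x,t)\mid\text{history}]=e(t)+O(t^2L^{-\beta/5}).\tag{19}
$$

Put $a=tL^{-\beta/4}$, and let $\mathcal A$ be the $2a$-neighbourhood of the past path. By (2), (6) and (18), the expected time spent in $\mathcal A$ before the exit is $\tilde O((t/a)^{1+\iota}a^2L^\delta)$. The same bound holds for a fresh walk from $x$.

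Cap the time spent outside $\mathcal A$ at $t^2L^\delta$, and divide by this number. This is an observable hidden on $\mathcal A\cap B(x,t-r)$. Apply Lemma 6 to the $r$-cells in $B(x,t-2r)$ that are within $a$ of the past path.

The remaining memory is blank on $B(x,t-3r)$. Erasing it affects the walk only after it comes within $4r$ of the boundary. By (3) and (18), this changes the expectation of the observable by $O(\eta+(b/t)^2)$. Lemma 5 then moves the starting point back to $x$, at cost $O(\eta)$.

Thus the expected times outside $\mathcal A$, with and without the history, differ by $O(\eta t^2L^\delta)$. This proves (19).

**Step 3: convergence of the clock.** Let $R\in[L/\Lambda,L]$ and $t\in[L^{1-\beta/2},L^{1-\beta/10}]$. By Lemma 7 and optional stopping for $|Y_i|^2$, the expected number of $t$-steps needed to leave $B(0,R)$ is $(R/t)^2(1+O(L^{-\beta/10}))$. Combining this with (18) and (19),
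$$
\Big|\frac{e(R)}{R^2}-\frac{e(t)}{t^2}\Big|\le CL^{-\beta/20}.
$$
Any two large radii $R\le R'\le R^{1+\beta/16}$ admit a common choice of $t$. Chaining these comparisons shows that $e(R)/R^2$ converges to a limit $e_g$, with error $O(R^{-c})$ uniformly in $g$.

For fixed $R$, as $g\to0$, $e(R)$ tends to the simple random walk value, which lies in $[R^2,(R+1)^2]$. Hence $e_g\to1$. In particular, $e_g>0$ for small $|g|$.

Finally, take $L$ and $t$ as in (17). By (18), (19) and Azuma's inequality, the $k$-th chain point is reached at time $ke_gt^2+o(R^2)$, in probability and uniformly for $k\le CR^2/t^2$. Together with (17), this proves the invariance principle, with $\sigma_g^2=1/(de_g)$. ∎
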